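\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{co}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\card}{\operatorname{card}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\begin{center}
{\bf \LARGE The Coulomb Gap in the Classical Impurity Band}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.4cm}

{\em Abstract:} {\small For the ground state of unit charges on randomly placed donors in $\R^3$, compensated by a Poisson process of acceptors, we prove that the mean number per unit volume of levels within $E$ of the Fermi level is at most $CE^3(\log 1/E)^{\gamma}$. Up to the logarithm, this is the Coulomb gap bound predicted by Efros and Shklovskii in 1975. It holds for every degree of compensation, and it extends to all charged excitations of bounded diameter (electronic polarons). For the lattice Coulomb glass in dimension $d=2,3$ with random compensating charges we obtain the predicted exponent $d$ in the same sense. For the cubic lattice with uniform compensation and Gaussian site energies we obtain the exponent $6/5$. This is short of the predicted value, but shows that the density of states vanishes at the Fermi level.}

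\section{{\large Introduction, background and notation}}

This paper deals with configurations of minimal Coulomb energy in a random environment. They describe localized electrons in a doped semiconductor at zero temperature. Our question is how many sites can gain or lose a charge at a small cost in energy. We begin with the two standard models.

\begin{defn}\label{band}
Fix $0<K<1$. The set $\cA$ of \emph{acceptors} is a Poisson process of intensity $K$ in $\R^3$. The set $\cD$ of \emph{donors} is either a Poisson process of intensity $1$ or the lattice $\Z^3$. The donors carry i.i.d.\ real \emph{site energies} $\phi_x$ with an arbitrary law, and these three objects are independent. Let $\Lambda=[0,L)^3$. A \emph{state} of the \emph{impurity band} is a vector $n\in\{0,1\}^{\cD\cap\Lambda}$, and its energy is
\begin{equation}\label{Hband}
H(n):=\sum_x\phi_xn_x+\frac12\sum_{x\ne x'}\frac{n_xn_{x'}}{|x-x'|}-\sum_{x,y}\frac{n_x}{|x-y|},
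\end{equation}
where $x,x'\in\cD\cap\Lambda$ and $y\in\cA\cap\Lambda$.
\end{defn}

Thus the donor $x$ has charge $n_x$ and each acceptor has charge $-1$. The Fermi level is included in $\phi_x$, so the total charge is not constrained. The \emph{classical impurity band} of \cite{SE} is the case of Poisson donors and constant $\phi_x$.

\begin{defn}\label{lattice}
Let $d\in\{2,3\}$, $\Lambda=[0,L)^d$ and $\cD=\Z^d$. Given site energies $\phi_x$ and \emph{compensating charges} $b_x$, the energy of a state of the \emph{lattice Coulomb glass} is
\begin{equation}\label{Hlat}
H(n):=\sum_x\phi_xn_x+\frac12\sum_{x\ne y}\frac{(n_x-b_x)(n_y-b_y)}{|x-y|},\qquad x,y\in\Z^d\cap\Lambda .
\end{equation}
\end{defn}

In both models the \emph{ground state} is the minimizer of $H$. If there are several, we select one by any measurable rule. The \emph{level} $\varepsilon_x$ of a donor is the energy with $n_x=1$ minus the energy with $n_x=0$, the other coordinates being those of the ground state. Changing one coordinate shows that
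\begin{equation}\label{one}
\varepsilon_x\le0\ \text{ if } n_x=1,\qquad \varepsilon_x\ge0\ \text{ if } n_x=0,
\end{equation}
and moving one charge shows that
\begin{equation}\label{two}
\varepsilon_{x'}-\varepsilon_x\ge|x-x'|^{-1}\qquad\text{if } n_x=1,\ n_{x'}=0 .
\end{equation}

Pollak \cite{Po} suggested that the interaction depletes the levels near $0$. Efros and Shklovskii \cite{ES} argued from (\ref{two}) that donors with $|\varepsilon_x|\le E$ should be about $1/E$ apart, and predicted that
\begin{equation}\label{ESlaw}
L^{-d}\card\{x:|\varepsilon_x|\le E\}\le CE^d
\end{equation}
in large samples. This is the integrated form of the bound $C|\varepsilon|^{d-1}$ for the density of states, and is known as the \emph{Coulomb gap}. It underlies their law of hopping conduction and has been seen in tunneling experiments \cite{ML}. Efros \cite{Ef} argued further that for $d=3$ the exponent is attained by polarons, that is, by single charges accompanied by a local rearrangement, while the gap for single sites is even harder. See \cite{ESS,MRD} for numerical work and \cite{MI,MW} for mean-field and marginal stability theories.

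The argument of \cite{ES} is not a proof. Inequality (\ref{two}) separates occupied sites from empty ones, but allows sites of one kind to cluster, and such clustering was reported in \cite{DLR}. In fact (\ref{one}) and (\ref{two}) do not imply any gap. Take $b_x\equiv1$ in (\ref{Hlat}) and let $\phi_x$ be uniform on $[-1,0]$. Then $n\equiv1$ is the ground state, $\varepsilon_x=\phi_x$, and the left side of (\ref{ESlaw}) tends to $E$. When the $\phi_x$ are independent with a bounded density, varying one of them in the manner of Wegner \cite{We} gives the bound $CE$ for the mean. We know of no earlier proof of a bound $o(E)$ for these models. Rigorous screening estimates are available for the Coulomb gas without disorder \cite{CH,Se,Th}, but they do not concern the levels.

Part of our argument resembles the proof of the following result of L\'opez Garc\'ia and Saff \cite[Theorem 2.1]{LS}. See \cite{BKMS} for recent refinements.

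\begin{theo}
Let $k$ be a symmetric lower semicontinuous kernel satisfying the maximum principle, and let $A$ be a compact set of finite Wiener energy $w(A)$. If each $a_N$ minimizes $U_N:=\sum_{i<N}k(\cdot,a_i)$ on $A$, then $N^{-2}\sum_{i\ne j\le N}k(a_i,a_j)$ and $U_N(a_N)/N$ both tend to $w(A)$.
\end{theo}

In that proof, optimality with respect to one point at a time is turned into a bound for potentials by averaging and the maximum principle. The energy is then recovered by adding up the costs of inserting the points. In our setting, from (\ref{one}) alone we bound the potential of the ground state, and by adding up insertion costs of acceptors we show that its energy is concentrated.

The step that produces the gap is a deformation of the disorder. A slight radial displacement of the acceptors in a spherical shell hardly changes their law, yet it shifts all levels inside the shell, as in a charged capacitor. Whenever a level passes near $0$, the ground state energy has an approximate corner. The two bounds above limit the number of corners. Using twelve shells at once, we rule out clustering.

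Several ingredients are borrowed. The use of the maximum principle for Coulomb minimizers goes back to Lieb (see \cite{RS}, and \cite{Th} for positive temperature), and our quadratic barrier is that of the obstacle problem \cite{Ca}. Concavity in the disorder is compared with energy fluctuations in \cite{AW}. Lemma \ref{corners} is a form of Alexandrov's gradient image argument, and plays the role of Minami's estimate \cite{Mi}. The passage between scales is modelled on \cite{FS}. Deformations that avoid the singularities of an interaction appear in \cite{Ri}.

Throughout, $\lambda:=\log(1/E)$. The positive constants $C,c$ may depend on the parameters of the model and on the number $\rho$ below, but never on $L$, $E$ or a length scale. Cubes are half-open and parallel to the axes, $|\cdot|$ also denotes Lebesgue measure, and $\|\cdot\|_m$ is the norm in $L^m(\PP)$. The results are stated in Section \ref{main} and proved in Sections \ref{pf1} and \ref{pf2}.

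\section{{\large Main results}}\label{main}

\subsection{The impurity band}\label{sub1}

We count polarons together with single sites.

\begin{defn}
Let $\rho\ge0$ and $E>0$. For a set $X$ of donors in $\Lambda$, let $n^X$ be the state that differs from the ground state $n$ exactly on $X$. We call $X$ a \emph{charged excitation} if
\[
\diam X\le\rho,\qquad \sum_xn^X_x\ne\sum_xn_x,\qquad H(n^X)\le H(n)+E .
\]
A donor is \emph{soft} if it belongs to a charged excitation. With $d=3$ for the impurity band, we put
\[
N_\rho(E):=\limsup_{L\to\infty}L^{-d}\,\EE\card\{x: x\text{ is soft}\}.
\]
\end{defn}

For $\rho=0$, a donor is soft exactly when $|\varepsilon_x|\le E$. In the statements below, $\gamma$ is an absolute constant.

\begin{theo}\label{thband}
For the impurity band with any $0<K<1$, any law of the site energies and any $\rho\ge0$,
\[
N_\rho(E)\le C\,E^3\,(\log 1/E)^{\gamma},\qquad 0<E\le1/3 .
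\]
\end{theo}

\begin{co}\label{cor}
Every vague limit point $\nu$, as $L\to\infty$, of the density of states measures $L^{-3}\,\EE\sum_x\delta_{\varepsilon_x}$ of the impurity band satisfies $\nu((-E,E))\le CE^3(\log 1/E)^{\gamma}$ for $0<E\le1/3$.
\end{co}

The theorem rests on an estimate for several cubes at once. A \emph{separated family of side $r$} consists of twelve cubes of side $r$ whose centers are more than $100r$ apart in the maximum norm. A cube in $\Lambda$ is \emph{inner} if its distance to $\partial\Lambda$ is at least $2L^{4/5}$. For a given separated family, $\cS$ denotes the event that each of its cubes contains a soft donor.

\begin{prop}\label{twelve}
Let $E$ be small, $\lambda^{10}\le r\le1/E$ and $L\ge L_0(E)$. For every separated family of inner cubes of side $r$ in the impurity band,
\[
\PP(\cS)\le C(\lambda^{21}Er)^6 .
\]
\end{prop}

\subsection{The lattice Coulomb glass}\label{sub2}

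On the lattice, an arbitrarily small amount of continuous randomness in the compensating charges gives the predicted exponent, in the plane as well as in space.

\begin{theo}\label{thlat}
Let $d\in\{2,3\}$. Assume that the $b_x$ are i.i.d.\ in $[0,1]$, and that their law dominates a positive multiple of Lebesgue measure on some interval. Let the $\phi_x$ be uniformly bounded and independent of the $b_x$, but otherwise arbitrary. Then for every $\rho\ge0$,
\[
N_\rho(E)\le C\,E^d\,(\log 1/E)^{\gamma},\qquad 0<E\le1/3 .
\]
\end{theo}

Without any random charges we obtain less.

\begin{theo}\label{thgauss}
Let $d=3$ and $b_x\equiv K\in(0,1)$, and let the $\phi_x$ be i.i.d.\ Gaussian with any mean and any positive variance. Then for every $\rho\ge0$,
\[
N_\rho(E)\le C\,E^{6/5}(\log 1/E)^{\gamma},\qquad 0<E\le1/3 .
\]
In particular $N_0(E)/E\to0$ as $E\to0$.
\end{theo}

\noindent\textbf{Remark:} All these results are upper bounds. We do not prove a matching lower bound, and we do not remove the logarithm. The exponent $3$ in Theorem \ref{thgauss} is left open, as is the planar case with Poisson acceptors or uniform compensation.

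\section{{\large Proofs of results from Subsection \ref{sub1}}}\label{pf1}

We need four lemmas. Fix a smooth radial probability density $\omega$ supported in the unit ball of $\R^3$, and let $g:=\omega*|\cdot|^{-1}$. Then $g$ is smooth, $0\le g(z)\le1/|z|$, $g(z)=1/|z|$ for $|z|\ge1$, and $|\nabla^jg(z)|\le C_j(1+|z|)^{-1-j}$. For the ground state $n$ set
\begin{gather*}
V(z):=\sum_{x\in\cD\cap\Lambda}n_x\,g(z-x)-\sum_{y\in\cA\cap\Lambda}g(z-y),\\
Y(z):=1+\card\big((\cD\cup\cA)\cap B(z,4)\big)+\sup_{B(z,4)}|V| .
\end{gather*}
If the terms coming from $B(z,4)$ are removed from $V$, what remains is harmonic in $B(z,3)$. Hence
\begin{equation}\label{deriv}
|\nabla V|+|\nabla^2V|\le CY(z)\qquad\text{on } B(z,2).
\end{equation}

\begin{lem}\label{potential}
If $L$ is large, $z\in\Lambda$ and $\dist(z,\partial\Lambda)\ge L^{4/5}$, then $\PP(Y(z)>Cu^4)\le Ce^{-cu}$ for $u\ge1$. Consequently $\|Y(z)\|_m\le Cm^4$ for $m\ge1$.
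\end{lem}

\noindent\textit{Proof.} Let $c_0:=\min(K,1-K)/4$. Call a donor $x$ \emph{regular} if
\[
|\phi_x|+\sum_{x'\in\cD\cup\cA,\ 0<|x'-x|<1}|x'-x|^{-1}\le M .
\]
We fix $M$ so large that a unit cube contains on average at most $c_0/2$ irregular donors. At a regular donor in $\Lambda$ we have $|V(x)-\varepsilon_x|\le M+g(0)$. Thus (\ref{one}) gives
\begin{equation}\label{reg}
V(x)\le C\ \text{ if } n_x=1,\qquad V(x)\ge-C\ \text{ if } n_x=0 .
\end{equation}

A cube of side $\ell$ is \emph{typical} if its numbers of donors, acceptors and irregular donors differ from $\ell^3$, $K\ell^3$ and $0$ by at most $c_0\ell^3$. The counts in unit cubes have finite range of dependence and exponential moments. By Chernoff's bound, a cube is therefore typical except with probability $Ce^{-c\ell^3}$. A typical cube in $\Lambda$ that has no regular donor with $n_x=1$ has total charge at most $-c_0\ell^3$. One that has no regular donor with $n_x=0$ has total charge at least $c_0\ell^3$.

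Divide a cube $\Omega\subset\Lambda$ of large side $R$ into $\lceil\sqrt R\,\rceil^3$ congruent cells, of side $\ell\le\sqrt R$. Call $\Omega$ \emph{good} if all its cells are typical. In that case let $\overline V$ be obtained from $V$ by replacing the terms coming from each cell with the Newtonian potential of the same total charge, spread uniformly over the cell. A cell at distance $t\ge3\ell$ from a point changes the value there by at most $C\ell^4/t^2$. Each of the boundedly many other cells changes it by at most $C\ell^3$. Therefore
\begin{equation}\label{block}
|V-\overline V|\le C(\ell R+\ell^3)\le CR^{3/2}\qquad\text{on }\R^3 .
\end{equation}
Let $F$ be the union of the closed cells containing a regular donor with $n_x=1$.

Suppose first that $\Omega=\Lambda$ is good. Then $|\nabla\overline V|\le CL$, so (\ref{reg}) and (\ref{block}) give $\overline V\le CL^{3/2}$ on $F$. Off $F$ the function $\overline V$ is subharmonic, and it vanishes at infinity. The same bound thus holds everywhere. Arguing likewise with $-\overline V$ and the donors with $n_x=0$, we get
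\begin{equation}\label{global}
|V|\le CL^{3/2}\qquad\text{on }\R^3 .
\end{equation}

Next let $\eta:=c_0/64$, and suppose that $\Omega$ is good and $|V|\le\eta R^2$ on $\Omega$. We claim that
\begin{equation}\label{local}
|V|\le CR^{3/2}\le\eta(R/2)^2\quad\text{on the concentric cube of side } R/2,
\end{equation}
provided $R$ exceeds a constant $R_*\ge16$. Let $w$ lie in the smaller cube and put $B:=B(w,R/8)$. The part of $V$ coming from outside $\Omega$ is bounded by $CR^2$ on $\Omega$, and is harmonic in $\Omega$ at distance more than $1$ from $\partial\Omega$. Hence $|\nabla\overline V|\le CR$ on $B(w,R/6)$, and so $\overline V\le CR^{3/2}$ on $F\cap\overline B$. On $B\setminus F$ we have $\Delta\overline V\ge4\pi c_0$, so $\overline V-c_0|\cdot-w|^2$ is subharmonic there. On $\partial B$ this function is at most $CR^{3/2}$, by (\ref{block}) and the choice of $\eta$. It follows that $\overline V(w)\le CR^{3/2}$. The lower bound is symmetric, and (\ref{local}) is proved.

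Let $R_*\le u\le L^{4/5}$. Consider $\Lambda$ and the cubes centered at $z$ with sides $2^{-j}L^{4/5}\ge u$, $j\ge0$. All are good except with probability $Ce^{-cu}$. Since $CL^{3/2}\le\eta L^{8/5}$, we can start from (\ref{global}) and iterate (\ref{local}). This gives $|V|\le\eta u^2$ on $B(z,4)$. For $u>L^{4/5}$ we have $L^3\le u^4$, and it suffices to bound $|V|$ by $g(0)$ times the number of points in $\Lambda$. The counting term in $Y(z)$ has a Poisson tail. \hfill$\Box$

\vspace{0.2cm}

The second lemma bounds the set on which a function has an approximate corner. We write $e_1,\dots,e_{12}$ for the standard basis of $\R^{12}$.

\begin{lem}\label{corners}
Let $I=[-\tau,\tau]^{12}$, $G:I\to\R$, and let $\Gamma\subset I$ be measurable. Let $E,D>0$ and $P,S\ge0$. Suppose that for each $t\in\Gamma$ there are $p_0,\dots,p_{12}\in\R^{12}$ such that
\begin{equation}\label{support}
G(t')\le G(t)+E+p_j\cdot(t'-t)+S|t'-t|^2,\qquad t'\in I,\quad 0\le j\le12 .
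\end{equation}
Suppose also that $|p_0|\le P$, and that for $1\le j\le12$
\begin{equation}\label{edges}
p_j-p_0=Z_jD\,(e_j+w_j),\qquad Z_j\in\R,\quad |Z_j|\ge1,\quad |w_j|\le1/7 .
\end{equation}
Then, with an absolute constant $C$,
\[
|\Gamma|\le C\Big(\frac ED\Big)^{12}\Big(1+\frac{P+S\tau}{D}\Big)^{12}.
\]
\end{lem}

\noindent\textit{Proof.} Put $G_1(t):=G(t)-S|t|^2$. For $t\in\Gamma$, (\ref{support}) says that
\[
G_1(t')\le G_1(t)+E+q\cdot(t'-t)
\]
for $q=p_j-2St$, and hence for every $q$ in the convex hull of these points. The hull contains a simplex with vertex $p_0-2St$ and edges $\pm D(e_j+w_j)$. The matrix with columns $w_j$ has norm less than $1/2$, so this simplex contains a ball of radius $2c_1D$, where $c_1>0$ is absolute. It therefore contains a ball of radius $c_1D$ whose center $p(t)$ belongs to the lattice $(c_1D/4)\Z^{12}$, and $|p(t)|\le P+C(S\tau+D)$. Choosing the best $q$ in this ball gives
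\[
G_1(t')\le G_1(t)+E+p(t)\cdot(t'-t)-c_1D\,|t'-t| .
\]
If $t,t'\in\Gamma$ and $p(t)=p(t')$, we add this to the same inequality with $t$ and $t'$ exchanged, and obtain $|t-t'|\le E/(c_1D)$. It remains to count the possible values of $p(t)$. \hfill$\Box$

\begin{lem}\label{scales}
Let $\mathcal X$ be a random finite subset of a cube of side $R$ in $\R^d$, $d\le3$. Let $a_m$ be the expected number of dyadic subcubes of side $2^{-m}R$ that meet $\mathcal X$. Suppose that for every $m\le m_0$ and every separated family of such subcubes, the probability that all twelve meet $\mathcal X$ is at most $B2^{-6m}$. Then $a_{m_0}\le C(1+B)(1+m_0)^C$ with an absolute constant $C$.
\end{lem}

\noindent\textit{Proof.} Let $12\le m\le m_0$, $q:=\lfloor m/12\rfloor$ and $B_0:=11\cdot201^3$. Any collection of more than $B_0$ cubes of generation $m$ contains a separated family. Hence a cube of generation $m-q$ contains more than $B_0$ cubes of generation $m$ meeting $\mathcal X$ with probability at most $2^{12dq}B2^{-6m}\le B2^{-3m}$. Therefore
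\[
a_m\le B_0\,a_{m-q}+2^{dm}B2^{-3m}\le B_0\,a_{m-q}+B .
\]
Since $m-q\le23m/24$, after at most $C\log(1+m_0)$ steps we reach some $m<12$, for which $a_m\le2^{36}$. \hfill$\Box$

\vspace{0.2cm}

The last lemma constructs the capacitor. Its vector field must vanish near the donors, where the interaction is singular, and must also have a small divergence. Fix $\psi\in C_c^\infty(B(0,2))$ with $\psi=1$ on $B(0,1)$, and put $a:=\lambda^{-3}$.

\begin{lem}\label{field}
Let $E$ be small, $z\in\R^3$ and $r\ge\lambda^{10}$. Suppose that no unit ball centered in $B(z,3r)$ contains more than $\lambda^2$ donors. Then there is a smooth vector field $\xi$, depending measurably on $\cD$, with the following properties.
\begin{itemize}
\item[(i)] $\xi$ vanishes outside the shell $r-1\le|y-z|\le2r+1$, and within distance $a$ of every donor.
\item[(ii)] $|\xi|\le C\lambda^2$, $|\nabla\xi|\le C\lambda^5$ and $|\dv\xi|\le C\lambda^2/r$.
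\item[(iii)] If $x$ is at distance at least $r/10$ from the shell, then
\[
\Big|\int\xi(y)\cdot\nabla_y\frac1{|y-x|}\,dy-4\pi r\,\psi\Big(\frac{x-z}r\Big)\Big|\le C\lambda^{-5}r .
\]
\end{itemize}
\end{lem}

\noindent\textit{Proof.} Let $\xi^0(y):=(\nabla\psi)((y-z)/r)$. Integration by parts shows that $\xi^0$ satisfies (iii) with no error.

Let $O$ be the open $3a$-neighborhood of $\cD\cap B(z,2r+1)$. Each component of $O$ contains at most $\lambda^2$ of these donors. Otherwise we could find more than $\lambda^2$ of them within distance $6a\lambda^2<1$ of one of them. So each component has diameter at most $6a\lambda^2$. By mollifying the indicator of the $2a$-neighborhood, we obtain $\chi\in C_c^\infty(O)$ with $|\nabla^j\chi|\le C_ja^{-j}$ and $\chi=1$ on the $a$-neighborhood.

Put $\xi:=\xi^0$ outside $O$. In each component of $O$ pick a donor $x_0$, let $v:=\xi^0(x_0)$, and put
\[
\xi(y):=(1-\chi)\xi^0-\tfrac12\nabla\chi\times\big(v\times(y-x_0)\big).
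\]
The curl of $\frac12v\times(y-x_0)$ is $v$, and so
\[
\dv\xi=(1-\chi)\dv\xi^0+\nabla\chi\cdot(v-\xi^0).
\]
Since $|v-\xi^0|\le Ca\lambda^2/r$ on the component, (i) and (ii) follow. Finally $|O|\le Ca^3\lambda^2r^3$. Thus $\int|\xi-\xi^0|\le C\lambda^{-5}r^3$, which gives (iii). \hfill$\Box$

\vspace{0.2cm}

\noindent\textbf{Proof of Proposition \ref{twelve}.} Let $Q_1,\dots,Q_{12}$ be the cubes and $z_1,\dots,z_{12}$ their centers. Call $\cD$ \emph{sparse} if the hypothesis of Lemma \ref{field} holds at every $z_l$. This fails with probability at most $Cr^3e^{-\lambda^2}$. If $\cD$ is sparse, let $\xi_l$ be the field given by the lemma at $z_l$, and otherwise let $\xi_l=0$. Let $W$ be the set where some $\xi_l$ is nonzero.

\smallskip
\emph{Step 1: the deformation.} Put $\tau:=r^{-3/4}$ and $I:=[-\tau,\tau]^{12}$. Write $\Theta=(\cD,\phi,\cA)$ for the sample. Let $\Theta_t$ be obtained from it by moving the acceptors with the time-one flow of $\sum_lt_l\xi_l$. The fields have disjoint supports, so these flows commute. They preserve $W$ and fix every point outside it.

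Given $\cD$, the acceptors of $\Theta_t$ form a Poisson process of intensity $KJ$, where $J=1$ off $W$ and $|\log J|\le C\lambda^2\tau/r$ for $t\in2I$. The two likelihood ratios between this process and $\cA$ have second moments $\exp(K\int(J-1)^2)$ and $\exp(K\int(J-1)^2/J)$. Both are at most $\exp(C\lambda^4r^{-1/2})\le2$. By the Cauchy--Schwarz inequality, for every event $\mathcal B$ and every $t\in2I$,
\begin{equation}\label{change}
\PP(\Theta\in\mathcal B)^2\le2\,\PP(\Theta_t\in\mathcal B),\qquad
\PP(\Theta_t\in\mathcal B)^2\le2\,\PP(\Theta\in\mathcal B).
\end{equation}

\smallskip
\emph{Step 2: concentration of the energy.} We add to $H$ a term that does not depend on the state:
\[
\widetilde H(n):=H(n)+\frac12\sum_{y,y'\in\cA\cap\Lambda}g(y-y'),\qquad G:=\min_n\widetilde H(n).
\]
In the ground state an acceptor feels the potential
\begin{equation}\label{Pi}
\begin{split}
\Pi(y)&:=\sum_{y'}g(y-y')-\sum_x\frac{n_x}{|x-y|}\\
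&=-V(y)-\sum_{|x-y|<1}n_x\Big(\frac1{|x-y|}-g(x-y)\Big).
\end{split}
\end{equation}
Let $\overline G$ be the conditional mean of $G$ given $\cD$, $\phi$ and $\cA\setminus W$. It exists because, given these data, $|G|$ is bounded by a quadratic polynomial in $\card(\cA\cap W)$. It takes the same value for all $\Theta_t$.

Cover the twelve shells by $Cr^3$ unit cubes centered at points $z\in\Z^3$. Resample the acceptors in the intersection of $W$ with one of these cubes, and denote the new quantities by primes. Let $\sigma$ be the difference of the new and old counting measures. The energy $\widetilde H$ of the old ground state changes by $\int\Pi\,d\sigma+\frac12\iint g(y-y')\,d\sigma(y)\,d\sigma(y')$. Points of $W$ are at distance at least $a$ from the donors, so (\ref{Pi}) gives
\[
G'-G\le Ca^{-1}\big(Y(z)+Y'(z)\big)^2 .
\]
By symmetry the same bound holds for $G-G'$. Lemma \ref{potential} now yields $\|G'-G\|_m\le C\lambda^3m^8$.

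Reveal $\cA\cap W$ one unit cube at a time. This writes $G-\overline G$ as a sum of martingale differences $\Delta_i$, each a conditional expectation of some $G-G'$. Burkholder's inequality \cite{Bu} gives $\|\sum\Delta_i\|_m\le m(\sum\|\Delta_i\|_m^2)^{1/2}$ for $m\ge2$. Taking $m=\lambda$ we get $\|G-\overline G\|_\lambda\le C\lambda^{12}r^{3/2}$. Hence, except with probability $(C/\lambda)^\lambda$,
\begin{equation}\label{G1}
|G-\overline G|\le\lambda^{13}r^{3/2}.
\end{equation}

\smallskip
\emph{Step 3: the good event.} By Lemma \ref{potential}, except with probability $Cr^3\exp(-c\lambda^{5/4})$,
\begin{equation}\label{G2}
Y(z)\le\lambda^5\qquad\text{for all } z\in\Z^3\cap\textstyle\bigcup_lB(z_l,3r).
\end{equation}
Define
\[
F_l(x):=\sum_{y\in\cA}\xi_l(y)\cdot\nabla_y\frac1{|y-x|}.
\]
Fix a sparse $\cD$ and a donor $x\in Q_j$. Then $x$ is at distance at least $r/10$ from all the shells. By Lemma \ref{field}, the Poisson sum $F_l(x)$ has mean $4\pi Kr\delta_{lj}+O(\lambda^{-5}r)$. Its terms are bounded by $C\lambda^2r^{-2}$, and its variance by $C\lambda^4/r$. By Bernstein's inequality it deviates from its mean by more than $1$ with probability at most $2\exp(-cr/\lambda^4)$. So, except with probability $C\lambda^2r^3\exp(-c\lambda^6)$,
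\begin{equation}\label{G3}
|F_l(x)-4\pi Kr\,\delta_{lj}|\le r/\lambda\qquad\text{for all } l,j \text{ and } x\in\cD\cap Q_j .
\end{equation}

Let $\cG$ be the event that $\cD$ is sparse and (\ref{G1})--(\ref{G3}) hold. Since $r\le1/E$, we have $\PP(\Theta\notin\cG)\le E^{24}$ for small $E$. By (\ref{change}),
\begin{equation}\label{bad}
\PP(\Theta_t\notin\cG)\le2E^{12},\qquad t\in2I .
\end{equation}

\smallskip
\emph{Step 4: corners.} Fix the sample, let $G(t)$ be the value of $G$ for $\Theta_t$, and set
\[
\Gamma:=\{t\in I:\Theta_t\in\cS\cap\cG\}.
\]
Let $t\in\Gamma$, and let $n$ be the ground state of $\Theta_t$. Choose charged excitations $X_1,\dots,X_{12}$ meeting $Q_1,\dots,Q_{12}$. Keeping these states fixed, let $h_0(t')$ and $h_j(t')$ be the values of $\widetilde H(n)$ and $\widetilde H(n^{X_j})$ for $\Theta_{t'}$, $t'\in2I$. Put $p_j:=\nabla h_j(t)$.

We first bound the second derivatives of $h_0$. By (\ref{G2}), at most $C\lambda^5r^3$ acceptors move between $\Theta_t$ and $\Theta_{t'}$. Each moves by at most $C\lambda^2\tau\le1/2$ and stays in $W$. Thus for every $y$ and every $t'\in2I$,
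\begin{equation}\label{logsum}
\sum_{y'\text{ moving}}(1+|y-y'|)^{-3}\le C\lambda^5\log r\le C\lambda^6 .
\end{equation}
For $t'=t$, it follows from (\ref{deriv}), (\ref{Pi}) and (\ref{G2}) that on $W$
\[
|\nabla\Pi|\le C\lambda^2a^{-2}=C\lambda^8,\qquad |\nabla^2\Pi|\le C\lambda^2a^{-3}=C\lambda^{11}.
\]
By (\ref{logsum}) these bounds persist for all $t'\in2I$, with $n$ kept fixed. Let dots denote derivatives in $t'$ along a unit vector. Then $|\dot y|\le C\lambda^2$ and $|\ddot y|\le C\lambda^7$ by Lemma \ref{field}, and
\[
\ddot h_0=\sum_y\big(\nabla\Pi(y)\cdot\ddot y+\dot y\cdot\nabla^2\Pi(y)\,\dot y\big)-\sum_{y,y'}\dot y\cdot\nabla^2g(y-y')\,\dot y' ,
\]
the sums being over the moving acceptors. Using (\ref{logsum}) once more, we get $|\ddot h_0|\le C\lambda^{20}r^3$.

Next let $j\ge1$ and $s_x:=n^{X_j}_x-n_x$. Up to a constant, $h_j-h_0$ equals $-\sum_{x\in X_j}s_x\sum_y|x-y|^{-1}$. The set $X_j$ has at most $C\lambda^2$ elements, and its convex hull is at distance at least $r/10$ from $W$. Therefore $|\ddot h_j-\ddot h_0|\le C\lambda^{14}r$. Now $G\le h_j$ on $2I$, $h_0(t)=G(t)$ and $h_j(t)\le G(t)+E$. So Taylor's formula gives (\ref{support}) for all $t'\in2I$, with
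\[
S:=\lambda^{21}r^3 .
\]

The $l$-th coordinate of $p_j-p_0$ is $-\sum_{x\in X_j}s_xF_l(x)$, computed for $\Theta_t$. On the convex hull of $X_j$ we have $|\nabla F_l|\le C\lambda^7$. So this coordinate equals $-F_l(x_j)\sum s_x+O(\lambda^9)$, where $x_j\in X_j\cap Q_j$. Here $\sum s_x$ is a nonzero integer and $r\ge\lambda^{10}$. Hence (\ref{G3}) gives (\ref{edges}) with
\[
D:=4\pi Kr,\qquad |w_j|\le C/\lambda .
\]

\smallskip
\emph{Step 5: counting.} By (\ref{bad}) and Markov's inequality, outside a set of samples of probability $CE^{12}$, the set $\{t'\in2I:\Theta_{t'}\notin\cG\}$ has smaller measure than a ball of radius $\tau/4$. Consider such a sample and a point $t\in\Gamma$ with $p_0\ne0$. The ball of radius $\tau/4$ about $t-\tau p_0/(2|p_0|)$ lies in $2I$, so it contains a point $t'$ with $\Theta_{t'}\in\cG$. Applying (\ref{G1}) at $t$ and $t'$, we find
\[
-2\lambda^{13}r^{3/2}\le G(t')-G(t)\le h_0(t')-h_0(t)\le-\tfrac14\tau|p_0|+S\tau^2 .
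\]
Thus $|p_0|\le P:=C\lambda^{21}r^{9/4}$, and also $S\tau=\lambda^{21}r^{9/4}$. Lemma \ref{corners} yields
\[
\frac{|\Gamma|}{|I|}\le C\Big(\frac E{r\tau}\,\lambda^{21}r^{5/4}\Big)^{12}=C(\lambda^{21}Er)^{12}.
\]
Finally we average the first inequality of (\ref{change}) over $t\in I$ and use (\ref{bad}):
\[
\PP(\cS)^2\le\frac2{|I|}\int_I\PP(\Theta_t\in\cS)\,dt\le CE^{12}+2\,\frac{\EE|\Gamma|}{|I|}\le C(\lambda^{21}Er)^{12}.
\]
\hfill$\Box$

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{thband}.} Since $N_\rho(E)\le1$, we may assume that $E$ is small. Let $r_0:=\lceil\lambda^{10}\rceil$, and let $R=2^{m_0}r_0$, where $m_0$ is the largest integer for which $R\le(\lambda^{21}E)^{-1}$. Then $m_0\le C\lambda$. Tile space by cubes of side $R$. As $L\to\infty$, the expected number of donors of $\Lambda$ outside the inner tiles is $o(L^3)$.

In an inner tile, Proposition \ref{twelve} gives $\PP(\cS)\le C(r/R)^6$ for every separated family of dyadic subcubes of side $r\ge r_0$. By Lemma \ref{scales}, the expected number of subcubes of side $r_0$ containing a soft donor is at most $C\lambda^{\gamma_1}$, with $\gamma_1$ absolute. The number of donors in such a subcube exceeds $2r_0^3$ by an amount whose mean is at most $C\exp(-cr_0^3)\le R^{-3}$. So the tile contains on average at most $C\lambda^{\gamma_1+30}$ soft donors. Dividing by $R^3\ge c(\lambda^{21}E)^{-3}$ completes the proof. \hfill$\Box$

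\vspace{0.2cm}

\noindent\textbf{Proof of Corollary \ref{cor}.} The mass of an open set is lower semicontinuous under vague convergence. Hence $\nu((-E,E))\le N_0(E)$. \hfill$\Box$

\section{{\large Proofs of results from Subsection \ref{sub2}}}\label{pf2}

In this section $E$ is small, $L\ge L_0(E)$, and $Q_1,\dots,Q_{12}$ is a separated family of inner cubes with centers $z_l$ and integer side $r\in[\lambda^{10},1/E]$. In each case we only need a substitute for Proposition \ref{twelve}.

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{thlat}.} We condition on $\phi$. For the ground state let
\[
U(x):=\sum_{y\ne x}\frac{n_y-b_y}{|x-y|}=\varepsilon_x-\phi_x .
\]
We claim that whenever all $b_y$ lie in $[0,1]$,
\begin{equation}\label{Ubound}
|U(x)|\le C,\qquad x\in\Z^d\cap\Lambda .
\end{equation}
Regard $\Z^d$ as a subset of $\R^3$. Spread each charge $n_y-b_y$ uniformly over the sphere of radius $1/4$ about $y$, and let $M\ge0$ be the supremum of the resulting potential. Suppose $M>0$. By the maximum principle, $M$ is attained at a point $z$ of a positively charged sphere. Its center $x$ has $n_x=1$, so $U(x)\le C$ by (\ref{one}). The potential $h$ of the other spheres is harmonic in $B(x,3/4)$. There $M-h\ge0$, while $M-h(z)\le4$ and $h(x)=U(x)$. Harnack's inequality gives $M\le U(x)+C\le C$. The infimum is treated in the same way, and (\ref{Ubound}) follows.

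Next we extract a Gaussian component from the law $\nu$ of $b_x$. Choose an interval $J=[\alpha-2\eta,\alpha+2\eta]$ and $\theta\in(0,1)$ such that $\nu\ge\theta(2\eta)^{-1}dx$ on $J$. Let $\nu_1$ be the law of the sum of a uniform variable on $[\alpha-\eta,\alpha+\eta]$ and an independent centered Gaussian of variance $\lambda^{-2}$. Then $\theta\nu_1\le\nu$ on $J$, and $\nu_1(\R\setminus J)\le2e^{-c\lambda^2}$. So $\nu$ is within $Ce^{-c\lambda^2}$ in total variation of a mixture $\theta\nu_1+(1-\theta)\nu_2$ of probability measures. We replace $\nu$ by this mixture at the sites of the twelve cubes.

Let $T_l$ be the set of sites of $Q_l$ at which $\nu_1$ is used, and let $t_l$ be the sum of their Gaussian variables. Put $\tau:=r^{d/2}$. At a total cost of at most $E^{12}$ in probability, including the change of law, we may restrict to the event that $\card T_l\ge\theta r^d/2$ and $|t_l|\le\tau$ for all $l$, and that all $b_x$ lie in $[0,1]$.

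Condition on the sets $T_l$, on all non-Gaussian variables, and on the deviations of the Gaussian variables from their average over each $T_l$. Then
\[
b=b^0+\sum_lt_l\,\kappa_l,\qquad \kappa_l:=\mathbf 1_{T_l}/\card T_l,
\]
where $b^0$ is fixed and $t\in\R^{12}$ has density at most $C(\lambda/\tau)^{12}$. Let $G(t):=\min_nH(n)$. Let $\Gamma$ be the set of $t\in[-\tau,\tau]^{12}$ for which $\cS$ holds and all $b_x$ lie in $[0,1]$. Put
\[
f_l(x):=\sum_{y\ne x}\frac{\kappa_l(y)}{|x-y|}\le\frac Cr .
\]
The energy of each state is a quadratic polynomial in $t$ whose Hessian has entries $\sum_x\kappa_j(x)f_l(x)\le C/r$. So for $t\in\Gamma$, (\ref{support}) holds with $S=C/r$, where $p_0$ is the gradient for the ground state and $p_j$ is the gradient for a charged excitation $X_j$ meeting $Q_j$.

The coordinates of $p_0$ are $-\sum_x\kappa_l(x)U(x)$, so we can take $P=C$ by (\ref{Ubound}). Those of $p_j-p_0$ are $-\sum_{x\in X_j}s_xf_l(x)$, with $s_x=n^{X_j}_x-n_x$. For $x\in Q_j$ we have $f_j(x)\ge1/(2r)$, and $f_l(x)\le1/(99r)$ if $l\ne j$. Moreover $\card X_j\le C$, and each $f_l$ varies by at most $Cr^{-2}\log r$ on $X_j$. Hence (\ref{edges}) holds with $D=1/(2r)$. Since $\tau\ge r$, Lemma \ref{corners} gives $|\Gamma|\le C(Er\tau)^{12}$, and therefore
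\[
\PP(\cS)\le C(\lambda Er)^{12}.
\]
We conclude as in the proof of Theorem \ref{thband}, taking the largest $R=2^{m_0}r_0$ with $R\le(\lambda E)^{-1}$. \hfill$\Box$

\vspace{0.2cm}

\noindent\textbf{Proof of Theorem \ref{thgauss}.} Let $V:=\sum_x(n_x-K)g(\cdot-x)$. The proof of Lemma \ref{potential} applies with the acceptors replaced by charges $-K$ at the lattice sites, a site being regular when $|\phi_x|\le M$. So, except with probability $E^{12}$,
\begin{equation}\label{Vlat}
|V|\le\lambda^5\qquad\text{on }\textstyle\bigcup_lB(z_l,2r).
\end{equation}
Put $\Psi_l:=\psi((\cdot-z_l)/r)$. Since $-\Delta g=4\pi\omega$,
\[
\sum_x(n_x-K)(\omega*\Psi_l)(x)=-\frac1{4\pi}\int V\Delta\Psi_l .
\]
As $\omega$ is radial, $|\omega*\Psi_l-\Psi_l|\le Cr^{-2}$, and this difference vanishes outside $B(z_l,3r)$. Thus (\ref{Vlat}) implies
\begin{equation}\label{charge}
\Big|\sum_x(n_x-K)\Psi_l(x)\Big|\le C\lambda^5r .
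\end{equation}

By orthogonal projection we can write $\phi=\phi^0+\sum_lt_l\Psi_l$, where $t$ is independent of $\phi^0$ and has density at most $C(r^{3/2})^{12}$. Fix $\phi^0$. Let $G(t):=\min_nH(n)-K\sum_x\phi_x$, and let $\Gamma$ be the set of $t$ for which $\cS$ and (\ref{Vlat}) hold. The energy of each state is affine in $t$. A charged excitation meeting $Q_j$ lies in the set where $\Psi_l=\delta_{lj}$ for all $l$. So Lemma \ref{corners} applies for every $\tau$, with $S=0$, $D=1$, $w_j=0$ and, by (\ref{charge}), $P=C\lambda^5r$. It gives $|\Gamma|\le C(\lambda^5Er)^{12}$, and therefore
\[
\PP(\cS)\le C(\lambda^5Er^{5/2})^{12}.
\]
We conclude as before, taking the largest $R=2^{m_0}r_0$ with $R\le(\lambda^5E)^{-2/5}$. \hfill$\Box$

\end{document}
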